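\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\jx}{\langle\xi\rangle}
\begin{document}

\title{Stable self-similar collapse of a counter-rotating vortex filament pair}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zakharov, and Klein, Majda and Damodaran, predicted that two almost parallel
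vortex filaments with circulations of opposite sign collapse in a self-similar
way. We prove that this happens for an open set of $2\pi$-periodic initial
configurations, without any symmetry, and for every circulation ratio close to
$-1$. The distance between the filaments vanishes like $d\sqrt{T-t}$. The
constant $d$ and the shape of the collapse do not depend on the initial
configuration.
\end{abstract}

\section*{Introduction}

A straight pair of counter-rotating vortices is unstable to long waves
\cite{Cr70}, and the instability drives the two filaments towards each other.
The model of \cite{Za88,KMD95} describes this motion. The filaments are the
curves $(u_j(t,s),s)\in\C\times\R$, with circulations $\Gamma_j$ and core
parameters $\alpha_j$, and they satisfy
\begin{equation}
\begin{aligned}
\partial_tu_1&=i\Big(\alpha_1\Gamma_1\partial_s^2u_1+\frac{\Gamma_2}{2}
\frac{u_1-u_2}{|u_1-u_2|^2}\Big),\\
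\partial_tu_2&=i\Big(\alpha_2\Gamma_2\partial_s^2u_2+\frac{\Gamma_1}{2}
\frac{u_2-u_1}{|u_2-u_1|^2}\Big).
\end{aligned}\label{KMD}
\end{equation}
Scaling arguments and numerical experiments led these authors to expect that,
when $\Gamma_1\Gamma_2<0$, smooth filaments collapse in finite time along a
self-similar solution. See also the survey \cite{BM13} and the numerical study
\cite{Ri19}. To justify this picture one has to find a self-similar profile
that can be reached from smooth data, and then show that it attracts the
nearby solutions. We do both.

Put $\kappa=(\alpha_1,\alpha_2,\Gamma_1,\Gamma_2)$, so that
$\kappa_0=(1,1,1,-1)$ is the pair of equal strength. We write $w=u_1-u_2$,
$\mathbb T=\R/2\pi\mathbb Z$ and $\jx=\sqrt{1+\xi^2}$.

\begin{theorem}
\label{main}There are an integer $k$, a nonempty open set
$\mathcal U\subset H^k(\mathbb T;\C^2)$ and a number $\delta>0$ with the
following property. For each $\kappa$ in a neighborhood of $\kappa_0$ there
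are $\nu\in\R$, $m\in\C\setminus\{0\}$ and a smooth even function without
zeros,
\[
W_\kappa(\xi)=m|\xi|^{1-2i\nu}+\cO(1),
\]
such that every solution of (\ref{KMD}) that starts in $\mathcal U$ collapses
at a finite time $T$ and at a single point $s_0\in\mathbb T$. For some
$\theta\in\R$ and all $|s-s_0|\le\pi$,
\begin{equation}
w(t,s)=e^{i\theta}(T-t)^{\frac12-i\nu}
\Big(W_\kappa(\xi)+\cO\big((T-t)^\delta\jx^{3/2}\big)\Big),\qquad
\xi=\frac{s-s_0}{\sqrt{T-t}}.\label{asy}
\end{equation}
The filaments converge uniformly as $t\to T$, and
\begin{gather}
\lim_{t\to T}\frac{\min_s|w(t,s)|}{\sqrt{T-t}}=d:=\min|W_\kappa|,\label{rate}\\
w(T,s)=(me^{i\theta}+o(1))|s-s_0|^{1-2i\nu}\quad\text{as }s\to s_0.\label{corner}
\end{gather}
For $\kappa=\kappa_0$ the profile is positive, $\nu=0$ and $0.74<d<0.77$.
\end{theorem}

Only $T$, $s_0$ and $\theta$ depend on the initial configuration. When the
strengths are equal, the filaments become mirror images of each other near the
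collapse, to leading order, even if they were not so initially, and their
difference ends in a corner. When the strengths differ, (\ref{corner}) allows
the corner to wind into a logarithmic spiral. The neighborhood of $\kappa_0$
is not explicit. The set $\mathcal U$ is a neighborhood of a periodic version
of the profile, and we do not claim that it contains small perturbations of
the straight pair.

Global solutions of (\ref{KMD}) near a straight co-rotating pair are obtained
in \cite{KPV03}. Standing waves, which never collapse, are constructed in
\cite{CGY} for the co-rotating pair and in \cite{GA} for the counter-rotating
pair. Examples of collapse for special configurations appear in
\cite{BM12,BM13}. The closest results to ours are those of Banica, Faou and
Miot. For $\kappa=\kappa_0$, and under the symmetry $u_2=-\bar u_1$, they find
self-similar solutions with a large slope at infinity \cite{BFM14} and use
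them to construct colliding filaments that are parallel at infinity
\cite{BFM17}. These solutions are perturbations of the free Schr\"odinger
evolution of a corner. They are built in $H^1$, starting from the time of the
collision, and their stability is not addressed. Our profile is of another
kind. Its second derivative is square integrable, which excludes the
oscillating tail of the free evolution, and the interaction is as strong as
the self-induction. There is no small parameter in its construction.

The main idea of the proof is to use a Laplace transform in $t$ and a Fourier
transform in $s$. The beam operator that governs $w$ then becomes a
multiplier, and multiplication by $-t+\frac34s^2$ becomes a heat operator. The
self-similar solution turns out to be close to a multiple of
$(-t+\frac34s^2)^{1/2}$. For this reason the profile equation and the
eigenvalue equation, which is of fourth order and far from self-adjoint, are
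both transformed into moderate perturbations of the Ornstein--Uhlenbeck
operator with a bounded potential. Three blocks of Hermite modes suffice to
control them. The constants that we need come from one convergent series and
twenty steps of a three-term recurrence, and they are listed in
Table~\ref{tab}.

The remaining tools are known. The use of a spectral gap in similarity
variables, with the time and place of the singularity chosen to remove the
symmetry modes, follows the scheme of \cite{MZ97,Do11}. The damping of high
derivatives in these variables is used in \cite{MRRS}. A self-similar profile
for the cubic Schr\"odinger equation is obtained from an explicit
approximation, with computer assistance, in \cite{DS}.

Section 1 introduces the similarity variables. Section 2 defines the transform
and derives the theorem from four propositions. The profile is constructed in
Section 3, and its spectrum is determined in Section 4. Section 5 continues
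the profile to nearby parameters, and Section 6 returns to periodic filaments.

\section{Setting the problem}

System (\ref{KMD}) is locally well posed in $H^k(\mathbb T;\C^2)$, $k\ge1$,
for data such that $w$ has no zeros. By the Moser and Gronwall inequalities, a
solution continues as long as $|w|$ is bounded away from zero.

Set $\beta_j=\alpha_j\Gamma_j$, $\gamma_1=\Gamma_2/2$ and
$\gamma_2=-\Gamma_1/2$. In the variables
\[
\ell=\sqrt{T-t},\qquad\tau=\log\frac{T}{T-t},\qquad\xi=\frac{s-s_0}{\ell},
\qquad u_j=\ell\,U_j(\tau,\xi),
\]
and with $W=U_1-U_2$, the equations become
\begin{equation}
\partial_\tau U_j=\tfrac12(U_j-\xi U_j')+i\beta_jU_j''+i\gamma_jF(W),\label{ss}
\end{equation}
where $F(W)=1/\overline W$. We modify $F$ where $|W|$ is small. Fix a smooth
function $G:\C\to\C$ that commutes with rotations, vanishes near $0$, and
equals $1/\bar y$ for $|y|\ge1/10$. From now on
\[
F(W)=\jx^{-1}G(W/\jx).
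\]
Thus $F(W)=1/\overline W$ wherever $|W|\ge\jx/10$.

Let $Y$ be the space of functions on $\R$ with finite norm
\[
\|f\|_Y^2=|f(0)|^2+|f'(0)|^2+\|f''\|_{L^2}^2 .
\]
We have $|f|\lesssim\jx^{3/2}\|f\|_Y$ and $|f'|\lesssim\jx^{1/2}\|f\|_Y$, and
$C_c^\infty$ is dense in $Y$ by Hardy's inequality. Adding the same affine
function to both filaments does not affect $w$. The phase space is therefore
the quotient $\cY$ of $Y^2$ by these pairs, with
\[
\|U\|^2=|W(0)|^2+|W'(0)|^2+\|U_1''\|_{L^2}^2+\|U_2''\|_{L^2}^2 .
\]

\begin{lemma}
\label{flow}The linear part of (\ref{ss}) generates a semigroup $S^0_\kappa$
on $\cY$ that multiplies $\|U_j''\|_{L^2}$ by $e^{-\tau/4}$. It is strongly
continuous in $(\tau,\kappa)$, and its generator has the maximal domain. The
map $F:Y\to Y$ is $C^1$ over $\R$, and $DF$ is Lipschitz on bounded sets.
\end{lemma}

\begin{proof}
The semigroup is
$f\mapsto e^{\tau/2}(e^{i\beta_j(1-e^{-\tau})\partial^2}f)(e^{-\tau/2}\xi)$.
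Here $e^{it\partial^2}f-f\in H^2$ is obtained by applying the Fourier
multiplier $(1-e^{-it\zeta^2})/\zeta^2$ to $f''$. This gives the norm and the
continuity. If $U$ lies in the maximal domain and has a real eigenvalue
$\lambda>1/2$, the Fourier transform of $U_j''$ is a multiple of
$|\zeta|^{2\lambda}e^{i\beta_j\zeta^2}$ on each half-line. So $U_j''=0$, and
then $U=0$. Hence the generator has the maximal domain.

For $f$ in a bounded subset of $Y$, the function $y=f/\jx$ satisfies
\[
|y|\lesssim\jx^{1/2},\qquad|y'|\lesssim\jx^{-1/2},\qquad
|y''|\lesssim\jx^{-1}(1+|f''|).
\]
All derivatives of $G$ are bounded. Therefore the second $\xi$-derivatives of
$F(W)$, $DF(W)f_1$ and $D^2F(W)(f_1,f_2)$ are at most
$C\jx^{-1}(1+|W''|+|f_1''|+|f_2''|)$, which is bounded in $L^2$.
\end{proof}

Equation (\ref{ss}) thus defines a local semiflow $\Phi^\tau_\kappa$ on $\cY$.
It is $C^1$ in $U$, jointly continuous in $(\tau,\kappa,U)$, and it commutes
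with rotations and with the reflection $\xi\mapsto-\xi$.

For $\kappa=\kappa_0$ we have $\partial_tw=i\partial_s^2(u_1+u_2)$, and as in
\cite{GA} the system reduces to the beam equation
\begin{equation}
\partial_t^2w+\partial_s^4w=\partial_s^2(1/\bar w).\label{beam}
\end{equation}
We identify $\cY$ with $Y\times L^2$ by $U\mapsto(W,i(U_1+U_2)'')$. We look
for a positive solution
\[
x(t,s)=\sqrt{-t}\,X(s/\sqrt{-t}),\qquad t<0,
\]
which gives an equilibrium $U_*=(x,\partial_tx)|_{t=-1}$. The real and
imaginary parts of a linearized perturbation satisfy
\[
\partial_t^2\phi+\partial_s^4\phi=c\,\partial_s^2(x^{-2}\phi)
\]
with $c=-1$ and $c=1$, respectively. So the complexified linearization of
(\ref{ss}) at $U_*$ is $L_{-1}\oplus L_1$, where
\[
L_c(\phi,\psi)=\Big(\tfrac12(\phi-\xi\phi')+\psi,\;
-\tfrac12(\psi+\xi\psi')-\phi''''+c(X^{-2}\phi)''\Big).
\]
A solution of the form $(-t)^a\phi(s/\sqrt{-t})$ corresponds to the eigenvalue
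$\lambda=\frac12-a$.

\section{The Hermite reduction}

Let $\E$ denote integration against the standard Gaussian measure in
$y\in\R$, and let $\cH$ be the corresponding $L^2$ space. The normalized
Hermite polynomials $e_j$ form an orthonormal basis. Define
\[
Ne_j=\tfrac j2e_j,\qquad D=N-\tfrac12,\qquad q=\frac{y^2}{2},\qquad
\omega=\frac{3q}{1+9q^2}\in[0,\tfrac12].
\]
For $t<0$ and $\Re\sigma\ge1/2$ put
\[
R=-t+\tfrac34s^2,\qquad z=\frac{3s^2}{4R}\in[0,1),
\]
\[
\cB_\sigma f(t,s)=\int_0^\infty p^{\sigma-1}e^{pt}\,
\E\big[e^{i\sqrt{3p/2}\,sy}f(y)\big]\,dp .
\]
Let $f$ be a polynomial times an element of $\cH$. Then $\cB_\sigma f$ is
smooth, $\cB_\sigma f(r^2t,rs)=r^{-2\sigma}\cB_\sigma f(t,s)$, and
\begin{equation}
\partial_t\cB_\sigma f=\cB_{\sigma+1}f,\qquad
\partial_s^2\cB_\sigma f=-\cB_{\sigma+1}(3qf).\label{der}
\end{equation}
By Plancherel's theorem the expectation has norm $\cO(p^{-1/4})$ in $L^2(ds)$.
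Hence $\cB_\sigma f(t,\cdot)$ and all its derivatives belong to
$L^2\cap L^\infty$.

From $\E[e^{i\theta y}e_j]=(i\theta)^je^{-\theta^2/2}/\sqrt{j!}$ we obtain
\begin{equation}
\cB_\sigma e_j=\frac{\Gamma(\sigma+j/2)}{\sqrt{j!}}\,
\frac{(i\sqrt{3/2}\,s)^j}{R^{\sigma+j/2}}.\label{Bej}
\end{equation}
It follows that $z\,\cB_\sigma f=\cB_\sigma Z_\sigma f$, where $Z_\sigma$ is
the weighted shift
\[
Z_\sigma e_j=-\frac{\sqrt{(j+1)(j+2)}}{2\sigma+j}\,e_{j+2}.
\]

Let $b_n=4^{-n}\binom{2n}{n}$ and
$P_n=Z_{1/2}^ne_0=(-1)^nb_n^{-1/2}e_{2n}$. We identify a power series
$\varphi=\sum\varphi_nz^n$ with the even element $\sum\varphi_nP_n$ of $\cH$.
In particular $1=e_0$. Products and inverses of power series are always taken
in the variable $z$, while $\omega$ acts by multiplication in $y$. We use the
two norms
\[
\|\varphi\|^2=\sum|\varphi_n|^2/b_n,\qquad
|\varphi|_*=\sum\mu_n|\varphi_n|,\qquad\mu_n=(2b_{n+1})^{-1/2}.
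\]
The weights of $Z_\sigma$ are at most those of $Z_{1/2}$ in modulus, and
these are $\sqrt{(j+2)/(j+1)}$, which decrease with $j$. The number $\mu_n$ is
the norm of $Z_{1/2}^n$ on $\{e_0,e_1\}^\perp$. So $|\cdot|_*$ defines a Banach
algebra $\cA$. For $\varphi\in\cA$ the operator $\varphi(Z_\sigma)$ is bounded
on $\cH$ and continuous in $\sigma$, and
\begin{equation}
\|\varphi(Z_\sigma)f\|\le|\varphi|_*\|f\|\quad\text{for }f\perp e_0,e_1.\label{mult}
\end{equation}
If $\varphi_0=0$, comparison of the weights also gives
\begin{equation}
\|\varphi(Z_\sigma)e_j\|\le\sqrt{\frac{j+2}{2j+2}}\;\|\varphi\|.\label{col}
\end{equation}

We seek the profile in the form
\begin{equation}
x=A^{-1/2}R^{1/2}h(z),\qquad g=1/h,\qquad v=g^2,\label{ansatz}
\end{equation}
where $A>0$ and $h$ is a real invertible element of $\cA$ with $h_0=1$. For
$\Re a\le1/2$ define, on the domain of $N$,
\[
M_c(a)=N-a+cA\,\omega\,v(Z_{1-a}).
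\]
This operator is Fredholm of index zero, because $N$ has compact resolvent.

\begin{lemma}
\label{inter}Let $f$ be in the domain of $N$, and let $\phi=R\,\cB_{1-a}f$.
Then
\[
\partial_t\phi=\cB_{1-a}(N-a)f,\qquad
\partial_s^2\phi=-\cB_{1-a}\big(3q(N-a)f\big),
\]
\[
\partial_t^2\phi+\partial_s^4\phi-c\,\partial_s^2(x^{-2}\phi)
=\cB_{2-a}\big((1+9q^2)M_c(a)f\big).
\]
\end{lemma}

\begin{proof}
The first identity follows from (\ref{Bej}). By (\ref{der}), the two sides of
the second have the same $t$-derivative. By homogeneity, both tend to zero as
$t\to-\infty$. Finally $x^{-2}\phi=A\,\cB_{1-a}v(Z_{1-a})f$, and the third
identity follows from (\ref{der}).
\end{proof}

The function $x$ is a multiple of $R\,\cB_{1/2}h$. So it solves (\ref{beam})
if $M_1(\frac12)h=0$, that is, if
\begin{equation}
Dh+A\,\omega g=0.\label{prof}
\end{equation}

\begin{definition}
For an even $f\in\cH$, let $[f]_0$, $[f]_1$, $[f]_2$ be the norms of its
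projections on $e_0$, on $e_2$, and on their orthogonal complement. For an odd
$f$ we use the same notation with $e_1$ and $e_3$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{P1} solves (\ref{prof}) and gives the equilibrium $U_*$.
Proposition \ref{P2} shows that its only modes that do not decay come from the
symmetries. Proposition \ref{P3} then gives an even solution
$e^{i\nu\tau}U_\kappa$ of (\ref{ss}) for each $\kappa$ near $\kappa_0$. Let
$W_\kappa$ be the difference of its components. Proposition \ref{P4} provides
the set $\mathcal U$ and the estimate (\ref{asy}), together with
\begin{equation}
|w(t,s)|\ge\tfrac15\sqrt{T-t+(s-s_0)^2},\qquad
\sum_j\|u_j(t')-u_j(t)\|_{L^\infty}\le K_0\sqrt{T-t},\label{freeze}
\end{equation}
for $|s-s_0|\le\pi$ and $t<t'<T$.

In particular the filaments converge uniformly, and they meet only at $s_0$.
Passing to the limit in (\ref{freeze}) with the help of (\ref{asy}), we get
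\[
|W_\kappa|\ge\jx/5,\qquad
|\varepsilon^{1-2i\nu}W_\kappa(\xi/\varepsilon)-W_\kappa(\xi)|\le K_0
\quad(0<\varepsilon<1).
\]
The first bound shows that the modification of $F$ does not affect the
profile. The profile is smooth because it solves a regular system of ordinary
differential equations. By the second bound $|\xi|^{2i\nu-1}W_\kappa(\xi)$ has
a limit $m$, with $|m|\ge1/5$, and the error is at most $K_0/|\xi|$. The limit
(\ref{rate}) follows from (\ref{asy}) and the lower bound in (\ref{freeze}).

Finally, fix $K>0$ and choose $t$ with $\sqrt{T-t}=|s-s_0|/K$. Then
(\ref{asy}) and (\ref{freeze}) give
\[
\limsup_{s\to s_0}\big||s-s_0|^{2i\nu-1}w(T,s)-me^{i\theta}\big|\le2K_0/K .
\]
Since $K$ is arbitrary, this proves (\ref{corner}).
\end{proof}

\section{The profile equation}

We first need a few matrix elements of $\omega$. As polynomials in $q$, the
$P_n$ are the Laguerre polynomials of parameter $-1/2$, normalized by
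$P_n(0)=1$. They satisfy
\begin{equation}
(n+\tfrac12)P_{n+1}=(2n+\tfrac12-q)P_n-nP_{n-1},\qquad
qP_n'=n(P_n-P_{n-1}).\label{rec}
\end{equation}
Let $Q_n=\E[P_n/(q-i/3)]$. The series of the incomplete gamma function gives
\[
Q_0=\sqrt{3\pi}\,e^{i(\pi/4-1/3)}
-\sum_{j\ge0}\frac{(-i/3)^j}{\frac12\cdot\frac32\cdots(j+\frac12)}
\approx0.8204341+1.7798666\,i .
\]
Moreover $Q_1=(1-2i/3)Q_0-2$, and for $n\ge1$ the $Q_n$ satisfy the recurrence
in (\ref{rec}) with $q=i/3$. An error in $Q_0$ is multiplied by
$|P_n(i/3)|\le\cosh(2\sqrt{n/3})$, which is less than $90$ for $n\le20$. The
values are in Table~\ref{tab}.

\begin{table}[ht]
\centering\small
$\begin{array}{r|rr|r|rr}
n&\Re Q_n&\Im Q_n&\|\omega e_{2n}\|^2&C_n&10^4r_n\\\hline
0&.82043&1.77987&.1027&.86068&0\\
1&.00701&1.23291&.0274&-.00166&9.6\\
2&-.26129&.86671&.0260&-.32483&-4.4\\
3&-.36037&.60860&.0264&-.43251&-3.4\\
4&-.38733&.42167&.0258&-.44928&-7.7\\
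5&-.38006&.28421&.0243&-.42629&-5.7\\
6&-.35623&.18228&.0226&-.38663&-1.9\\
7&-.32489&.10646&.0209&-.34139&1.2\\
8&-.29090&.05013&.0194&-.29601&3.2\\
9&-.25694&.00852&.0180&-.25312&4.2\\
10&-.22448&-.02188&.0169&-.21389&4.5\\
11&-.19425&-.04371&.0159&-.17872&4.2\\
12&-.16661&-.05896&.0150&-.14761&3.8\\
13&-.14164&-.06915&&-.12036&3.2\\
14&-.11930&-.07547&&-.09673&2.6\\
15&-.09947&-.07883&&-.07636&2.0\\
16&-.08198&-.07994&&-.05889&1.5\\
17&-.06663&-.07937&&-.04398&1.0\\
18&-.05323&-.07754&&-.03133&0.6\\
19&-.04159&-.07480&&-.02064&0.4\\
20&-.03153&-.07142&&-.01168&0.1
\end{array}$
\caption{Values within one unit of the last digit. The numbers $C_n$ and $r_n$
are defined in (\ref{Cn}).}\label{tab}
\end{table}

By orthogonality,
\begin{equation}
\E\frac{P_lP_n}{q-i/3}=P_l(i/3)\,Q_n\qquad(l\le n).\label{PQ}
\end{equation}
For a real polynomial $\pi(q)$ we have
\begin{equation}
\E[\omega\pi]=\tfrac13\Re\E\frac{\pi}{q-i/3},\qquad
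\E[\omega^2\pi]=\tfrac16\Im\E\frac{q\pi'+(\frac12-q)\pi}{q-i/3}.\label{mom}
\end{equation}
The second formula is an integration by parts, since
$\omega^2=-\frac q2\partial_q(1+9q^2)^{-1}$. With (\ref{rec}) it gives the
column
\[
\|\omega e_{2n}\|^2=\frac{b_n}{6}\Im\big[(n+\tfrac12)P_n(i/3)Q_{n+1}
-nP_{n-1}(i/3)Q_n\big].
\]

\begin{lemma}
\label{blocks}We have $\langle\omega e_0,e_0\rangle>.273$,
$\langle\omega e_1,e_1\rangle>.271$, and
$[\omega f]_i\le\sum_j\Omega_{ij}[f]_j$, where for even and odd $f$,
respectively,
\[
\Omega=\begin{pmatrix}.274&.002&.168\\.002&.139&.092\\.168&.092&.5\end{pmatrix},
\qquad
\Omega=\begin{pmatrix}.272&.110&.078\\.110&.175&.117\\.078&.117&.5\end{pmatrix}.
\]
For even $f$ we also have $[D^{-1}\omega f]_2\le.152\,\|f\|$.
\end{lemma}

\begin{proof}
Formula (\ref{mom}) gives, to five decimals,
\[
\begin{array}{c|ccccc}
j&\langle\omega e_j,e_j\rangle&|\langle\omega e_j,e_{j+2}\rangle|&
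\langle\omega e_{j+2},e_{j+2}\rangle&\|\omega e_j\|^2&\|\omega e_{j+2}\|^2\\\hline
0&.27348&.00165&.13816&.10274&.02737\\
1&.27114&.10953&.17484&.09155&.05601
\end{array}
\]
The entries $\Omega_{02}$ and $\Omega_{12}$ follow by Pythagoras' theorem, and
$\Omega_{22}$ follows from $\omega\le1/2$. For the last claim, Table~\ref{tab}
gives
\[
\sum_{n=2}^{12}\frac{\|\omega e_{2n}\|^2}{(n-\frac12)^2}
+\Big(\frac{1/2}{12.5}\Big)^2<.0231<.152^2 .
\]
\end{proof}

For a real even $g\in\cH$ with $\langle\omega g,e_0\rangle>0$, set
\[
A(g)=\frac1{2\langle\omega g,e_0\rangle},\qquad
\Psi(g)=-A(g)D^{-1}\omega g .
\]
Then $\Psi(g)_0=1$, and (\ref{prof}) becomes $h=\Psi(1/h)$. Our approximate
solution is
\[
h^*=1+\frac{z^2}{21-14z},\qquad g^*=\frac1{h^*}=1-\frac{z^2}{21-14z+z^2}.
\]
Let $\tilde g$ be the Taylor polynomial of $g^*$ of degree $12$. For $n\ge3$ we
have $h^*_{n+1}/h^*_n=2/3$ and, by induction,
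$1/2\le g^*_{n+1}/g^*_n\le3/5$. Adding the terms of degree at most $12$ and
bounding the tails by geometric series, we find
\begin{equation}
\begin{gathered}
\|h^*-1\|\le.112,\qquad|h^*-1|_*\le.201,\\
\|g^*-1\|\le.107,\qquad|g^*|_*\le1.172,\qquad\|g^*-\tilde g\|\le.0005 .
\end{gathered}\label{star}
\end{equation}
Since $b_n\mu_n^2=(n+1)/(2n+1)$, the Cauchy--Schwarz inequality gives
\begin{equation}
\begin{aligned}
|\varphi|_*&\le.817\,[\varphi]_1+.75\,[D\varphi]_2&&\text{if }\varphi_0=0,\\
|\varphi|_*&\le.16\,\|D\varphi\|&&\text{if }\varphi_0=\dots=\varphi_{20}=0.
\end{aligned}\label{CS}
\end{equation}
The same argument shows that the domain of $D$, restricted to even functions,
embeds compactly in $\cA$.

\begin{lemma}
\label{res}We have $\langle\omega\tilde g,e_0\rangle=.2868\ldots$, and the
residual $r=\Psi(\tilde g)-h^*$ satisfies
\[
[r]_1\le.0014,\qquad[r]_2\le.0039,\qquad|r|_*\le.017 .
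\]
\end{lemma}

\begin{proof}
By (\ref{PQ}) and (\ref{mom}), $\E[\omega\tilde gP_n]=C_n/3$, where
\begin{equation}
C_n=\Re\sum_{l=0}^{12}g^*_l\,P_{\min(l,n)}(i/3)\,Q_{\max(l,n)},\qquad
r_n=-\frac{b_nC_n}{(2n-1)C_0}-h^*_n .\label{Cn}
\end{equation}
Table~\ref{tab} gives the bound on $[r]_1$, as well as
\[
\sum_{n=2}^{20}r_n^2/b_n\le.0034^2,\qquad\sum_{n=1}^{20}\mu_n|r_n|\le.0105 .
\]
For $n>20$ we have $|C_n|\le1.018\,|Q_n|$, because
$\sum_{l\le12}g^*_lP_l(i/3)\approx.98144+.26976\,i$. By Parseval's identity,
\[
\sum_{n>20}b_n|Q_n|^2=3\Im Q_0-\sum_{n\le20}b_n|Q_n|^2\approx.00384<.0039 .
\]
So the part $\varphi$ of $\Psi(\tilde g)$ of degree above $20$ satisfies
$\|D\varphi\|\le1.018\sqrt{.0039}/(2C_0)\le.037$. Hence
$\|\varphi\|\le.00181$ and $|\varphi|_*\le.00592$. For the same part of $h^*$
the two norms are below $.00009$ and $.00014$. Combining these bounds proves
the lemma.
\end{proof}

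\begin{proposition}
\label{P1}Equation (\ref{prof}) has a solution with $1.7\le A\le1.78$ and
\begin{equation}
\begin{gathered}
{[h]_1}\le.025,\qquad[h]_2\le.13,\qquad[Dh]_2\le.43,\qquad|g|_*\le1.272,\\
[v]_1\le.05,\qquad\|v-1\|\le.325,\qquad|v-1|_*\le.62 .
\end{gathered}\label{encl}
\end{equation}
The corresponding profile satisfies $\frac12\jx\le X\le C\jx$ and
$\min X=A^{-1/2}\in(.74,.77)$. The equilibrium $U_*$ has a smooth even
representative with bounded first derivative, whose higher derivatives belong
to $L^2\cap L^\infty$. Also $\xi U_*'''\in L^2$.
\end{proposition}

\begin{proof}
Let $\mathcal K\subset\cA$ be the closed convex set of real series
$h=h^*+\eta$ with
\[
\eta_0=0,\qquad[\eta]_1\le.025,\qquad[\eta]_2\le.018,\qquad|\eta|_*\le.067 .
\]
Take $h\in\mathcal K$. By the Neumann series $g=1/h$ exists, with
$|g|_*\le1.272$ and $|gg^*|_*\le1.491$. Since $g-g^*=-gg^*\eta$, estimates
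(\ref{mult}) and (\ref{star}) give
\[
\|g-1\|\le.107+1.491\cdot.031\le.154,\qquad
\|gg^*-1\|\le.107+1.172\cdot.154\le.288 .
\]
Let $e=g-\tilde g$. Then $e_0$ is orthogonal to $e$, and $[e]_1\le.025$.
Applying (\ref{col}) to the linear term of $\eta$ and (\ref{mult}) to the rest,
we get
\[
[e]_2\le.817\cdot.288\cdot.025+1.491\cdot.018+.0005\le.0333,\qquad
\|e\|\le.0417 .
\]
By Lemma \ref{blocks},
\[
[\omega e]_0\le.0057,\qquad[\omega e]_1\le.00654,\qquad[\omega e]_2\le.019 .
\]
Therefore $1.7\le A(g)\le1.78$, and the number
$\epsilon=A(g)/A(\tilde g)-1=-2A(g)\langle\omega e,e_0\rangle$ satisfies
$|\epsilon|\le.021$. Now
\[
\Psi(g)-h^*=r-A(g)D^{-1}\omega e+\epsilon\,\Psi(\tilde g).
\]
The left side has no constant term. By Lemmas \ref{blocks} and \ref{res} and
by (\ref{CS}),
\begin{align*}
[\Psi(g)-h^*]_1&\le.0014+3.56\cdot.00654+.021\cdot.0014<.025,\\
[\Psi(g)-h^*]_2&\le.0039+1.78\cdot.152\cdot.0417+.021\cdot.116<.018,\\
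|\Psi(g)-h^*|_*&\le.017+1.78\,(1.634\cdot.00654+.75\cdot.019)\\
&\qquad+.021\cdot.218<.067 .
\end{align*}
Thus $h\mapsto\Psi(1/h)$ maps $\mathcal K$ into itself. It is continuous, and
its image is bounded in the domain of $D$. Schauder's theorem gives a fixed
point.

At the fixed point $\|g-1\|^2\le.025^2+(.107+.0333)^2\le.143^2$. The bounds
(\ref{encl}) follow from $v-1=(g+1)(g-1)$ and
$[Dh]_2\le1.78\,(.168+.5\cdot.143)$.

We have $X=A^{-1/2}(1-z)^{-1/2}h(z)$, where $(1-z)^{-1}=1+\frac34\xi^2$, and
$h(z)\ge1-.067z$ on $[0,1]$. This proves the claims on $X$. In particular
$F(X)=1/X$, so $U_*$ is an equilibrium.

By Lemma \ref{inter}, the components of $U_*''$ are linear combinations of
$\cB_{1/2}(\omega g)$ and $\cB_{1/2}(q\omega g)$ at $t=-1$. So $U_*''$ and its
derivatives belong to $L^2\cap L^\infty$. By homogeneity the same is true of
$\xi U_*'''$. For even $f$,
\[
\cB_{1/2}f(-1,s)=\sqrt\pi\,\E\big[fe^{-3s^2y^2/8}\big],
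\]
and the $L^1$ norm of this function is at most $C\,\E|f/y|$. This is finite in
both cases. Hence $U_*''\in L^1$, and $U_*'$ is bounded.
\end{proof}

\section{The eigenvalue equation}

Let $S_\kappa$ be the semigroup obtained from (\ref{ss}) by replacing $F(W)$
with $DF(X)W=-X^{-2}\overline W$. We write $S=S_{\kappa_0}$ for the linearized
flow at $U_*$.

\begin{lemma}
\label{comp}Let $\kappa_n\to\kappa_0$, and let $V_n\to0$ weakly in $\cY$ with
$\limsup\|V_n\|\le1$. Then
$\limsup\|S_{\kappa_n}(\tau)V_n\|\le e^{-\tau/4}$. The same bound holds for
$e^{\tau L_c}V_n$.
\end{lemma}

\begin{proof}
Let $W_n(\tau)$ be the difference of the components of
$S^0_{\kappa_n}(\tau)V_n$. It tends to zero weakly in $Y$, and hence in
$C^1_{loc}$. With Lemma \ref{flow}, this proves the bound for
$S^0_{\kappa_n}$. The local smoothing estimate \cite{KPV91}
\[
\sup_s\int_\R\big||\partial_s|^{1/2}e^{it\partial_s^2}f\big|^2dt
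\le C\|f\|_{L^2}^2
\]
shows that $W_n''$ is bounded in $L^2(0,\tau;H^{1/2}_{loc})$. By
interpolation, $W_n\to0$ in $L^2(0,\tau;H^2_{loc})$. By Proposition \ref{P1},
$X^{-2}=\cO(\jx^{-2})$, and its first two derivatives are $\cO(\jx^{-3})$. So
the region $|\xi|>K$ contributes $\cO(1/K)$ to $\|X^{-2}W_n\|_Y$. It follows
that $\int_0^\tau\|X^{-2}W_n\|_Y\to0$, and Duhamel's formula completes the
proof.
\end{proof}

Thus the essential norm of $e^{\tau L_c}$ is at most $e^{-\tau/4}$. We use the
following facts about such quasi-compact semigroups \cite[Section V.3]{EN}.
For $\delta<1/4$, the spectrum of $L_c$ in $\Re\lambda\ge-\delta$ consists of
finitely many eigenvalues of finite algebraic multiplicity. In this half-plane
$\lambda-L_c$ is Fredholm of index zero. On the complementary spectral
subspace the semigroup is $\cO(e^{-\delta\tau})$.

Both $L_c$ and $M_c(a)$ preserve parity. The next lemma holds for each parity
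separately.

\begin{lemma}
\label{link}Let $\Re a\le1/2$. If $M_c(a)$ is onto, then $\frac12-a$ is not an
eigenvalue of $L_c$.
\end{lemma}

\begin{proof}
Put $\lambda=\frac12-a$, and define
\[
E(a)f=(\phi,\partial_t\phi)|_{t=-1},\qquad
J(a)f=\big(0,\cB_{2-a}((1+9q^2)f)\big)|_{t=-1},
\]
where $\phi=R\,\cB_{1-a}f$. These maps take values in $Y\times L^2$. They are
continuous in $(a,f)$, for $f$ in the domain of $N$ and in $\cH$,
respectively. By Lemmas \ref{flow} and \ref{inter},
\begin{equation}
(\lambda-L_c)E(a)=J(a)M_c(a).\label{EJ}
\end{equation}
By (\ref{Bej}), the range of $J(a)$ contains $(0,R^{a-2}\pi(\xi/\sqrt R))$ for
every polynomial $\pi$. By Weierstrass' theorem it is dense in
$\{0\}\times L^2$. For $\psi\in C_c^\infty$, the first component of
$(\lambda-L_c)(0,\psi)$ is $-\psi$. Hence
\begin{equation}
\operatorname{ran}(\lambda-L_c)+\operatorname{ran}J(a)\quad
\text{is dense in }Y\times L^2.\label{dense}
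\end{equation}
If $M_c(a)$ is onto, then (\ref{EJ}) and (\ref{dense}) show that
$\lambda-L_c$ has dense range. Being Fredholm of index zero, it is invertible.
\end{proof}

Write $B=v(Z_{1-a})-1$. This operator raises the Hermite index by at least
two. By (\ref{mult}), (\ref{col}) and (\ref{encl}),
\begin{equation}
\begin{gathered}
{[Be_0]_1}\le.05,\qquad\|Be_0\|\le.33,\qquad\|Be_1\|\le.29,\\
\|Be_2\|,\|Be_3\|\le.27,\qquad\|Bf\|\le.62\,\|f\|\quad(f\perp e_0,e_1).
\end{gathered}\label{B}
\end{equation}

\begin{lemma}
\label{inj}The operator $M_c(a)$ is injective in the following cases:

(i) on even functions, for $-1\le c\le0$ and $\Re a=1/2$;

(ii) on odd functions, for $-1\le c<0$ and $\Re a=1/2$;

(iii) on odd functions, for $c=1$ and $\Re a\le1/2$.
\end{lemma}

\begin{proof}
Suppose that $M_c(a)f=0$, and put $x_j=[f]_j$. We use Lemma \ref{blocks},
(\ref{B}) and $A\le1.78$.

(i) Let $p_j=[f+Bf]_j$. Then
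\[
p_0=x_0,\qquad p_1\le.05x_0+x_1,\qquad p_2\le.33x_0+.27x_1+1.62x_2 .
\]
We have $|n-a|\ge n-\frac12$ for $n\ge1$, and
$|c|A\le1.81\,\big|a+|c|A\langle\omega e_0,e_0\rangle\big|$. So the three
blocks of the equation give
\begin{align*}
x_0&\le1.81\,(.002p_1+.168p_2),\\
x_1&\le3.56\,(.002p_0+.139p_1+.092p_2),\\
x_2&\le.271\,(p_0^2+p_1^2+p_2^2)^{1/2}.
\end{align*}
Let $K$ be the least number such that $(p_0,p_1,p_2)\le K(.32,.72,1)$. Then
$(x_0,x_1,x_2)\le K(.31,.69,.35)$, and hence
$(p_0,p_1,p_2)\le K(.31,.71,.86)$. Therefore $K=0$ and $f=0$.

(ii) Let $\hat f$ be $f$ with the sign of its $e_1$ component reversed. Since
$De_1=0$, we have $\Re\langle(N-a)f,\hat f\rangle\ge x_1^2+2x_2^2$. In
$\Re\langle\omega f,\hat f\rangle$ the terms that couple $e_1$ to the other
modes cancel. Thus
\begin{align*}
\Re\langle\omega f,\hat f\rangle&\le-.271x_0^2+.175x_1^2+.234x_1x_2+.5x_2^2,\\
|\langle Bf,\omega\hat f\rangle|&\le.29x_0(.135x_0+.211x_1+.5x_2)\\
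&\qquad+(.27x_1+.62x_2)(.078x_0+.117x_1+.5x_2).
\end{align*}
Divide $\Re\langle M_c(a)f,\hat f\rangle=0$ by $|c|A$, and use
$1/(|c|A)\ge.561$. We obtain
\begin{align*}
0&\ge.23x_0^2+.35x_1^2+.31x_2^2-.09x_0x_1-.2x_0x_2-.45x_1x_2\\
&\ge.03\,(x_0^2+x_1^2+x_2^2).
\end{align*}
The last step uses $.2x_0x_2\le.15x_0^2+.07x_2^2$ and
$.45x_1x_2\le.25x_1^2+.21x_2^2$.

(iii) Put $x_*^2=x_1^2+x_2^2$. Since $0\le\omega\le1/2$, we have
$|\langle\omega Bf,f\rangle|\le\frac12\langle\omega f,f\rangle+\frac14\|Bf\|^2$.
Dividing $\Re\langle M_1(a)f,f\rangle=0$ by $A$ gives
\begin{align*}
0&\ge.56x_*^2+.135x_0^2-.135x_0x_*-\tfrac14(.29x_0+.62x_*)^2\\
&\ge.11x_0^2-.23x_0x_*+.46x_*^2 .
\end{align*}
This form is positive definite, so $f=0$.
\end{proof}

The remaining case contains the rotation mode, which is $M_1(\frac12)h=0$.

\begin{lemma}
\label{rot}On even functions, the only eigenvalue of $L_1$ with
$\Re\lambda\ge0$ is $\lambda=0$, and it is algebraically simple.
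\end{lemma}

\begin{proof}
Let $\Re a\le\frac12$ and $a\neq\frac12$. Put $g_a=g(Z_{1-a})$ and
\[
d_a=\frac{h(Z_{1-a})-h(Z_{1/2})}{a-\frac12}.
\]
Since $g_a-g_{1/2}=-(a-\frac12)g_ad_ag_{1/2}$ and $M_1(\frac12)h=0$, we have
\[
\Delta(a):=\frac{M_1(a)h}{a-\frac12}=-h+A\omega k_a,\qquad
k_a=-g_a^2d_ae_0-g_ad_ag .
\]

We first bound $k_a$. We have $Z_\sigma P_l=\frac{l+1/2}{l+\sigma}P_{l+1}$.
This factor has modulus at most one, and it differs from one by at most
$|\sigma-\frac12|/(l+\frac12)$. So the coefficient of $P_{l+n}$ in $d_aP_l$ has
modulus at most $H_n|h_n|$, where $H_n=\sum_{j<n}(j+\frac12)^{-1}$. Now
$H_0=0$, $H_1=2$, and $H_n\le2.1+.4(n-\frac12)$ for $n\ge2$. Also
$b_n/b_{l+n}\le\mu_l^2$ for $n\ge1$. By (\ref{encl}),
\[
\|d_aP_l\|\le\mu_l\big(.05^2+(2.1\cdot.13+.4\cdot.43)^2\big)^{1/2}\le.45\,\mu_l .
\]
Therefore $k_a\perp e_0$ and $\|k_a\|\le2\cdot.45\,|g|_*^2\le1.46$. By
dominated convergence, $k_a$ and $\Delta(a)$ extend continuously to
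$a=\frac12$.

Next we show that, for all $\Re a\le\frac12$, the map
\begin{equation}
(f,\beta)\mapsto M_1(a)f+\beta\Delta(a),\qquad f\perp e_0,\quad\beta\in\C,
\label{bord}
\end{equation}
is injective. Suppose that it vanishes at $(f,\beta)$. We may assume that
$\beta$ is $0$ or $1$. With $\varrho=Bf+\beta k_a$, the equation is
\begin{equation}
(N-a)f+A\omega(f+\varrho)=\beta h.\label{bord2}
\end{equation}
Put $K^2=\frac12[f]_1^2+\frac32[f]_2^2$. By (\ref{encl}) and (\ref{B}),
\[
\|\varrho\|\le.635K+1.46\beta,\qquad|\langle h,f\rangle|\le.112K .
\]
Completing the square gives
$\Re\langle\omega(f+\varrho),f\rangle\ge-\frac18\|\varrho\|^2$. Pairing
(\ref{bord2}) with $f$, we find
$K^2\le\frac{1.78}8\|\varrho\|^2+.112\beta K$. Hence
$K\le.472\|\varrho\|+.112\beta$, and so $K\le1.15\beta$. If $\beta=0$, then
$f=0$. If $\beta=1$, then $[f]_1\le1.63$, $[f]_2\le.94$ and
$\|\varrho\|\le2.2$. Since $\varrho\perp e_0$, the $e_0$ component of
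(\ref{bord2}) gives
\[
1\le1.78\,(.002\cdot1.63+.168\cdot.94+.169\cdot2.2)<.95 ,
\]
which is impossible.

The map (\ref{bord}) has index zero, so it is onto. If $a\ne\frac12$, then
$\Delta(a)$ lies in the range of $M_1(a)$. Thus $M_1(a)$ is onto, and Lemma
\ref{link} applies.

It remains to consider $\lambda=0$. Let $V=E(\frac12)h$, a nonzero element of
$\ker L_1$. Dividing (\ref{EJ}) by $a-\frac12$ shows that
$J(a)\Delta(a)+E(a)h$ lies in the range of $L_1$, which is closed. Let
$a\to\frac12$. Since (\ref{bord}) is onto, we conclude that
$\operatorname{ran}L_1+\C V$ contains $\operatorname{ran}J(\frac12)$. By
(\ref{dense}) it is the whole even subspace. As $L_1$ has index zero, its
kernel is $\C V$ and $V\notin\operatorname{ran}L_1$.
\end{proof}

\begin{proposition}
\label{P2}There is a decomposition $\cY=\cY^u\oplus\R\,iU_*\oplus\cY^s$ that
is invariant under $S$. The space $\cY^u$ is spanned over $\R$ by
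\[
V_1=-\tfrac12(U_*-\xi U_*'),\qquad V_2=U_*',
\]
and $S(\tau)$ multiplies $V_1$, $V_2$ and $iU_*$ by $e^\tau$, $e^{\tau/2}$ and
$1$. On $\cY^s$ the norm of $S(\tau)$ decays exponentially.
\end{proposition}

\begin{proof}
For each parity, let $n(c)$ be the total algebraic multiplicity of the
eigenvalues of $L_c$ in $\Re\lambda\ge0$. The operator $e^{L_c}$ is continuous
in $c$ in norm. So $n(c)$ is upper semicontinuous, and it is locally constant
where there is no eigenvalue on the imaginary axis. By Lemma \ref{flow}, only
affine functions contribute at $c=0$. They give the eigenvectors $(1,0)$ and
$(\xi,0)$, so $n(0)=1$ for each parity. By Lemmas \ref{link} and \ref{inj},
there are no imaginary eigenvalues for $-1\le c<0$. Hence $n(-1)\le1$ for each
parity.

The solutions $\partial_tx$ and $\partial_sx$ of the linearized equation give
the even eigenvector $V_1$ and the odd eigenvector $V_2$ of $L_{-1}$. They
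belong to $\cY$ by Proposition \ref{P1}, and their eigenvalues are $1$ and
$1/2$. So they account for $n(-1)$. By Lemmas \ref{link}, \ref{inj} and
\ref{rot}, the operator $L_1$ contributes only the simple eigenvalue $0$, whose
eigenvector is $iU_*$. The decay on $\cY^s$ follows from quasi-compactness.
\end{proof}

\section{Unequal circulations}

A change of $\kappa$ changes the dispersion, so $S_\kappa$ is not continuous
in norm. We therefore work with the flow over a long time, for which the
defect is small. Indeed,
\begin{equation}
\limsup_{\kappa\to\kappa_0}\|S_\kappa(\tau)-S(\tau)\|\le2e^{-\tau/4}.\label{defect}
\end{equation}
To see this, take $\kappa_n\to\kappa_0$ and unit vectors $V_n$ with weak limit
$V$. Apply Lemma \ref{comp} to $V_n-V$, and strong continuity to $V$.

Near the circle $\Sigma=\{e^{i\theta}U_*\}$ we use the coordinates
\[
U=e^{i\theta}(U_*+V),\qquad V=(V^u,V^s)\in\cY^u\times\cY^s .
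\]
We identify $\cY^u$ with $\R^2$ by the basis $V_1,V_2$, and put
$|V|=\max(|V^u|,\|V^s\|)$. Fix a time $\tau_1$, and let
$\Lambda=\operatorname{diag}(e^{\tau_1},e^{\tau_1/2})$. By equivariance,
$\Phi_\kappa^{\tau_1}$ has the form
\[
(\theta,V)\mapsto(\theta+\vartheta_\kappa(V),\mathcal P_\kappa(V)),\qquad
\mathcal P_\kappa(V)=(\Lambda V^u,0)+\mathcal R_\kappa(V).
\]
By Lemma \ref{flow} and Gronwall's inequality,
$\|D\Phi_\kappa^{\tau_1}(U)-S_\kappa(\tau_1)\|\to0$ as
$(\kappa,U)\to(\kappa_0,U_*)$. By (\ref{defect}) and Proposition \ref{P2}, we
can choose $\tau_1$ large and then $r_0$ small so that, for $\kappa$ near
$\kappa_0$,
\begin{equation}
|\Lambda^{-1}|\le\tfrac1{10},\qquad
\operatorname{Lip}\mathcal R_\kappa\le\tfrac1{10}\quad\text{on }|V|\le r_0 .
\label{lip}
\end{equation}
Moreover $\mathcal R_\kappa(0)\to0$ as $\kappa\to\kappa_0$.

\begin{proposition}
\label{P3}For $\kappa$ near $\kappa_0$, equation (\ref{ss}) has an even
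solution $e^{i\nu\tau}U_\kappa$, where $U_\kappa=U_*+V_\kappa$ and
$V_\kappa\to0$ as $\kappa\to\kappa_0$. For $\kappa=\kappa_0$ we have
$V_\kappa=0$ and $\nu=0$.
\end{proposition}

\begin{proof}
The equation $\mathcal P_\kappa(V)=V$ is equivalent to
\[
V=\big(-(\Lambda-1)^{-1}\mathcal R^u_\kappa(V),\ \mathcal R^s_\kappa(V)\big).
\]
By (\ref{lip}) the right side is a contraction of the ball $|V|\le r_0$. Its
unique fixed point satisfies $|V_\kappa|\le2|\mathcal R_\kappa(0)|$.

The reflection and the maps $\Phi_\kappa^\tau$ commute with
$\Phi_\kappa^{\tau_1}$. By uniqueness, $U_\kappa$ is even, and
$\Phi_\kappa^\tau U_\kappa$ is a rotation of $U_\kappa$ for small $\tau$. By the
semigroup property this holds for all $\tau$, and the angle is linear in
$\tau$.
\end{proof}

\section{Periodic filaments}

We take $k=80$, a value that we have not tried to lower. Let $\chi$ be a
smooth function that equals one on $[-\pi,\pi]$ and is supported in $(-4,4)$.
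Given a periodic solution $u$ and a choice of $(T,s_0)$, define
\[
U(\tau,\xi)=\ell^{-1}\chi(\ell\xi)\,u(t,s_0+\ell\xi),\qquad
\rho=\sqrt{\ell^2+(s-s_0)^2}\quad(|s-s_0|\le\pi).
\]
The norm of $\cY$ does not control $W/\jx$ for large $\xi$. The next lemma
recovers this control, and it estimates the effect of the cutoff.

\begin{lemma}
\label{apriori}There are $r_1,K_0>0$ with the following property, for $\kappa$
near $\kappa_0$. Suppose that $T\le1$ and that, at $t=0$,
\begin{equation}
|w|\ge\rho/4,\qquad
\|u\|_{L^\infty}+\ell^{k-3/2}\|\partial_s^ku\|_{L^2}\le K .\label{init}
\end{equation}
Then, as long as $t<T$ and $\operatorname{dist}(U(\tau),\Sigma)\le r_1$, the
solution continues and satisfies (\ref{freeze}). Moreover $U$ solves
(\ref{ss}) with an error of norm at most $C\ell$ in $\cY$, where $C$ depends
only on $K$.
\end{lemma}

\begin{proof}
We take $r_1\le1$. Since $\chi=1$ on a full period,
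$\|\partial_s^2u\|_{L^2(\mathbb T)}\lesssim\ell^{-1/2}$. While
$|w|\ge\rho/10$, the equation also gives
$\|\partial_tu\|_{L^2}\lesssim\ell^{-1/2}$. Consider a time interval on which
$\ell$ decreases by at most a factor two. The increment of $u$ is
$\cO(\ell^{3/2})$ in $L^2$ and $\cO(\ell^{-1/2})$ in $H^2$, so it is
$\cO(\ell)$ in $L^\infty$. Summing over such intervals proves the second
inequality in (\ref{freeze}), with a constant $K_0\ge1$ that does not depend on
$r_1$.

Since $X\ge\jx/2$, we can choose $r_1$ so that $|w|\ge\rho/4$ wherever
$\rho\le100K_0\ell$. Let $(t',s)$ be any other point. The ratio $\rho/\ell$
increases with time. Let $t\le t'$ be the time at which $\rho=100K_0\ell$ at
$s$, or let $t=0$ if there is no such time. Then
\[
|w(t',s)|\ge\tfrac14\rho(t,s)-K_0\ell(t)\ge.24\,\rho(t,s)\ge\tfrac15\rho(t',s).
\]
This improves the assumption $|w|\ge\rho/10$. So (\ref{freeze}) holds by
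continuity, and the solution continues.

We next bound the high derivatives. In this paragraph $U_j$ and $W$ denote the
rescaled functions without cutoff, on the circle of length $2\pi/\ell$. Let
$n^2=\sum_j\|U_j^{(k)}\|_{L^2}^2$. For $\kappa$ near $\kappa_0$,
\[
\frac{dn}{d\tau}\le-\frac{2k-3}4\,n+\|(1/W)^{(k)}\|_{L^2}.
\]
On the period we have $|W|\ge\jx/5$, $|W'|\lesssim\jx^{1/2}$ and
$\|W''\|_{L^2}\lesssim1$. The leading term $W^{(k)}/W^2$ has norm at most
$36n$. The other terms are multiples of $W^{-1}\prod_i(W^{(j_i)}/W)$, with
$j_i<k$ and $\sum j_i=k$. Here $W'/W$ is bounded, and $1/W$ is bounded in
$L^2\cap L^\infty$. For $2\le j<k$, interpolation gives
\[
\|W^{(j)}\|_{L^2}\lesssim(1+n)^{\frac{j-2}{k-2}},\qquad
\|W^{(j)}\|_{L^\infty}\lesssim(1+n)^{\frac{j-3/2}{k-2}}.
\]
In each product the exponents add up to less than one. Since
$(2k-3)/4>39$, it follows that $n\le C$. We also have
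$\|u\|_{L^\infty}\le K+K_0$. By interpolation,
$\|u\|_{H^3(\mathbb T)}\le C\ell^{-3/2}$.

Finally, translate so that $s_0=0$, and let $\tilde\rho=\sqrt{\ell^2+s^2}$ on
$\R$. The error in (\ref{ss}) is $\ell\,\mathcal E_j(\ell\xi)$, where
\[
\mathcal E_j=-i\beta_j(2\chi'\partial_su_j+\chi''u_j)
+i\gamma_j\big(\chi/\bar w-\tilde\rho^{-1}G(\chi w/\tilde\rho)\big).
\]
By (\ref{freeze}) this function is supported in $\pi\le|s|\le4$, where $|w|$
and $\tilde\rho$ are bounded below. Since
$\|\partial_sw\|_{L^4}^2\lesssim\|w\|_{L^\infty}\|w\|_{H^2}$, the error has
norm
\[
\ell^{5/2}\|\partial_s^2\mathcal E\|_{L^2}
\le C\ell^{5/2}(1+\|u\|_{H^3})\le C\ell .
\]
\end{proof}

For $\varepsilon>0$ consider the configuration
\[
u^\varepsilon(s)=\varepsilon\,U_*\big(2\sin(s/2)/\varepsilon\big).
\]
It is smooth, and it is $2\pi$-periodic because $U_*$ is even.

\begin{proposition}
\label{P4}For small $\varepsilon$ there are a neighborhood $\mathcal U$ of
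$u^\varepsilon$ in $H^k(\mathbb T;\C^2)$ and a number $\delta>0$ with the
following property. For $\kappa$ near $\kappa_0$ and $u(0)\in\mathcal U$, there
are $T$, $s_0$ and $\theta_\infty$ such that the solution exists on $[0,T)$,
satisfies (\ref{freeze}), and
\[
\|U(\tau)-e^{i(\theta_\infty+\nu\tau)}U_\kappa\|\le Ce^{-\delta\tau}.
\]
\end{proposition}

\begin{proof}
\emph{The initial data.} For small $\eta\in\R^2$ set
$T=\varepsilon^2(1+\eta_1)$ and $s_0=\varepsilon\eta_2$. By Proposition
\ref{P1} and the inequality $|2\sin(s/2)|\ge2|s|/\pi$ on $[-\pi,\pi]$, the
configuration $u^\varepsilon$ satisfies (\ref{init}) strictly, with $K$
independent of $\varepsilon$ and $\eta$. As $\varepsilon\to0$, the
corresponding $U(0)$ converges in $\cY$, uniformly in $\eta$, to
\[
(1+\eta_1)^{-1/2}U_*\big(\eta_2+\sqrt{1+\eta_1}\,\xi\big)
=U_*+\eta_1V_1+\eta_2V_2+o(|\eta|).
\]
Indeed, the convergence holds in $C^2_{loc}$. In the second derivative, the
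term that contains $U_*''$ carries a factor $\cos^2(s/2)$, so a change of
variables shows that its $L^2$ tails are uniformly small. The other terms are
$\cO(\varepsilon)$ on an interval of length $\cO(1/\varepsilon)$.

Let $(\theta_n,V^{(n)})$ be the coordinates of $U(n\tau_1)$. Fix $r\le r_0$
small. Then take $\kappa$ close to $\kappa_0$, $\varepsilon$ small and
$\mathcal U$ small. We can arrange that (\ref{init}) holds, that
\[
|V^{(0)}-(\eta,0)|\le r/10\quad\text{for }|\eta|\le r,
\]
and that the orbits of $\Phi_\kappa$ that start in $|V|\le r$ stay within
$r_1/2$ of $\Sigma$ up to time $\tau_1$.

Suppose that $|V^{(j)}|\le r$ for $j\le n$. By Lemma \ref{apriori} and
Gronwall's inequality, the solution continues to $\tau=(n+1)\tau_1$ within
$r_1$ of $\Sigma$, and
\begin{equation}
\begin{aligned}
V^{(n+1)}&=\mathcal P_\kappa(V^{(n)})+\cO(\varepsilon e^{-n\tau_1/2}),\\
\theta_{n+1}&=\theta_n+\vartheta_\kappa(V^{(n)})+\cO(\varepsilon e^{-n\tau_1/2}).
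\end{aligned}\label{iter}
\end{equation}
By (\ref{lip}), for $\varepsilon$ and $\kappa-\kappa_0$ small this gives
\[
V^{(n+1)}=(\Lambda V^{(n),u},0)+R_n,\qquad|R_n|\le r/5 .
\]

\emph{The time and place of the collapse.} Let $\varphi:[0,\infty)\to[0,1]$ be
continuous, equal to one on $[0,r/2]$ and to zero on $[3r/4,\infty)$. Put
$\pi_n=\prod_{j\le n}\varphi(|V^{(j)}|)$ and
\[
\Theta(\eta)=V^{(0),u}+\sum_{n\ge0}\pi_n\Lambda^{-n-1}R_n^u,
\]
where the sum stops as soon as $\pi_n=0$. This map is continuous on
$|\eta|\le r$, and $|\Theta(\eta)-\eta|\le r/10+r/45$. By Brouwer's theorem it
has a zero, which we fix.

Suppose that $\pi_j=1$ for all $j<n$. Then $\Theta(\eta)=0$ gives
\[
V^{(n),u}=-\sum_{j\ge n}\pi_j\Lambda^{n-j-1}R_j^u .
\]
So $|V^{(n),u}|\le r/45$. Also $\|V^{(n),s}\|\le r/5$, and therefore
$\pi_n=1$. By induction the solution exists for all $\tau$, and Lemma
\ref{apriori} applies on the whole interval $[0,T)$.

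\emph{Convergence.} Let $d_n=\sup_{j\ge n}|V^{(j)}-V_\kappa|$. Subtract the
fixed point equation from (\ref{iter}). Read the stable component forwards and
the unstable component backwards. By (\ref{lip}),
\[
d_{n+1}\le\tfrac15d_n+Ce^{-n\tau_1/2}.
\]
So $d_n$ decays exponentially. By (\ref{iter}), the same holds for
$\theta_{n+1}-\theta_n-\nu\tau_1$ modulo $2\pi$. This proves the estimate at the
times $n\tau_1$, and Gronwall's inequality extends it to the times in between.
\end{proof}

\end{document}
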